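# Long-time existence and convergence of the pseudo-Calabi flow on Kähler surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every compact Kähler surface the pseudo-Calabi flow exists smoothly for all time, from every initial Kähler metric. If the Kähler class contains a metric of constant scalar curvature, the flow converges exponentially to one. This settles the conjecture of Chen and Zheng in complex dimension two. We also show that the flow is the limit of a JKO-type scheme with a Bregman cost, namely Rubinstein's Ricci iteration.

## 1. Introduction

On a compact connected Kähler manifold, the *pseudo-Calabi flow* is
$$
\partial_t\omega(t)=-\operatorname{Ric}(\omega(t))+\operatorname{HRic}(\omega(t)),\tag{1}
$$
where $\operatorname{HRic}$ is the harmonic part of the Ricci form. It extends the normalized Kähler–Ricci flow to arbitrary Kähler classes. Its fixed points are the constant scalar curvature Kähler (cscK) metrics.

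Chen and Zheng conjectured that the flow always exists for all time, and asked whether it converges whenever the class contains a cscK metric [CZ, Conjecture 8.3 and Question 8.5].

### Previous results

- If $c_1$ is proportional to the Kähler class, (1) is the Kähler–Ricci flow, and Cao [Cao] proved long-time existence.
- Chen–Zheng [CZ] proved short-time existence and uniqueness, extension under a Ricci curvature bound, and exponential convergence for data $C^{2,\alpha}$-close to a cscK metric.
- Cheng–Tian [CT] proved global existence and convergence when the initial volume form is $C^0$-close to that of a cscK metric. They also treated certain classes near a Kähler–Einstein class.
- Tian–Zheng [TZ] settled both problems for torus-invariant metrics on toric manifolds.
- Rubinstein [R] introduced the Ricci iteration
$$
\frac{\omega_{k+1}-\omega_k}{\tau}=-\operatorname{Ric}(\omega_{k+1})+\operatorname{HRic}(\omega_{k+1}).\tag{2}
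$$
K. Zhang [Z] proved that it has a unique smooth solution for all $k$ when $\tau$ is below a threshold depending only on the manifold and the class. He recorded its convergence to (1) as $\tau\to0$ as an open conjecture.

### New results

Throughout, $X$ is a compact connected Kähler surface.

**Theorem 1.** *For every smooth Kähler metric on $X$, the solution of (1) starting from it exists and is smooth for all $t\ge0$. It converges smoothly as $t\to\infty$ if and only if its class contains a cscK metric. In that case the limit is cscK and the convergence is exponential.*

No symmetry, smallness or condition on the class is assumed. The main step is that entropy alone controls the flow. The notation is fixed in Section 2.

**Theorem 2.** *Let $\varphi(t)$, $0\le t\le T\le1$, be a smooth solution with $\operatorname{Ent}(\varphi(t))\le A$ for all $t$. For $0<t_1\le t\le T$,*
$$
\omega_{\varphi(t)}\ge C^{-1}\omega,\qquad \|\varphi(t)\|_{C^k}\le C_k ,
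$$
*with constants depending only on $(X,\omega)$, $A$, $t_1$ and $k$.*

**Theorem 3.** *Let $\omega_k^\tau$ and $\omega(t)$ solve (2) and (1) on $X$ with the same initial metric. For all $T$ and $j$ there is $C$ such that, for all sufficiently small $\tau$,*
$$
\max_{k\tau\le T}\|\omega_k^\tau-\omega(k\tau)\|_{C^j}\le C\tau .
$$

We do not settle the conjecture in dimensions three and higher. Section 4 uses dimension two in an essential way.

### Method

Our reading of (2) as a JKO scheme follows Rankin and Wong [RW]. In a gradient flow, an intractable squared distance can be replaced by an explicit cost, such as a Bregman divergence, whose mixed Hessian is the metric.

The flow (1) is the gradient flow of the K-energy for the Dirichlet metric, and the Bregman divergence of the Monge–Ampère energy is such a cost. As in [RW, §5], the cost dominates the part of the energy that is not bounded below. This bounds the entropy on finite time intervals. The JKO scheme of the same cost is (2).

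Passing from entropy to smoothness needs new estimates. The obstacle identified in [CT] is the lack of a Hölder estimate for the linearized complex Monge–Ampère equation. We avoid that estimate by balancing two logarithms:

- The trace-free part of $\operatorname{HRic}$ has $L^2$ norm $O(|\log\delta|^{-1/2})$ on background balls of radius $\delta$.
- The critical Sobolev constant is $O((\log W)^{1/2})$, where $W$ bounds the trace of the evolving metric.

At the scale $\delta=W^{-N}$, with $N$ large, the product of these two quantities is small.

## 2. The Bregman cost and the entropy bound

### Notation

Fix a Kähler form $\omega$ in the class. After a parabolic rescaling, $\int\omega^2=1$. Write $dd^c=i\partial\bar\partial$. For a Kähler potential $\varphi$, set
$$
\omega_\varphi=\omega+dd^c\varphi,\qquad \mu=\omega_\varphi^2=e^F\omega^2,\qquad w=\operatorname{tr}_\omega\omega_\varphi,\qquad \sigma=\operatorname{tr}_{\omega_\varphi}\omega=e^{-F}w .
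$$
Let $g_{i\bar j}$ be the coefficients of $\omega_\varphi$, and put $\Delta f=g^{i\bar j}f_{i\bar j}$ and $|\nabla f|^2=g^{i\bar j}f_if_{\bar j}$. Integrals and $L^p$ norms of functions use $\mu$ unless stated otherwise. Define
$$
\operatorname{Ent}(\varphi)=\int F\,\mu\ge0,\qquad E(\varphi)=\tfrac13\int\varphi\,(\omega^2+\omega\wedge\omega_\varphi+\omega_\varphi^2).
$$
We normalize $E(\varphi)=0$, so that $\|\varphi\|_\infty\le\operatorname{osc}\varphi$.

Put $s=\int\operatorname{Ric}(\omega)\wedge\omega$ and $\theta=\operatorname{Ric}(\omega)-s\omega$. There is a smooth function $P$ such that
$$
H:=\theta+dd^cP\quad\text{satisfies}\quad H\wedge\omega_\varphi=0 .
$$
We normalize $P$ so that $0$ is a median of $P$ with respect to $\mu$. The eigenvalues of $H$ relative to $\omega_\varphi$ are opposite, and we call them $\pm|H|$. Then
$$
|H|^2\mu=-H\wedge H,\qquad \int|H|^2\mu=-\int\theta^2 .\tag{3}
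$$
Since $\operatorname{HRic}(\omega_\varphi)=s\omega_\varphi+H$, the flow is
$$
\dot\varphi=F+s\varphi+P-\int(F+s\varphi+P)\,\mu .\tag{4}
$$
Write $\Box=\partial_t-\Delta$. From $\dot F=\Delta\dot\varphi$ and $\Delta\varphi=2-\sigma$ we get
$$
\Box F=R:=2s-\operatorname{tr}_{\omega_\varphi}\operatorname{Ric}(\omega),\qquad \Box\varphi=\dot\varphi-2+\sigma .\tag{5}
$$

### The cost

The Dirichlet metric on potentials modulo constants is
$$
(\xi,\xi)_u=2\int i\partial\xi\wedge\bar\partial\xi\wedge\omega_u .
$$
Our cost is the Bregman divergence
$$
\mathcal B(u,v)=E(u)-E(v)-\int(u-v)\,\omega_u^2
=\tfrac13\int i\partial(u-v)\wedge\bar\partial(u-v)\wedge(2\omega_u+\omega_v),
$$
which is Aubin's functional $I-J$. Differentiating the first expression and inspecting the second gives
$$
d_u\mathcal B(\xi)=(u-v,\xi)_u,\qquad (u-v,u-v)_u\le3\mathcal B(u,v).\tag{6}
$$
In particular $-d_vd_u\mathcal B=(\cdot,\cdot)_u$. This is the compatibility condition of [RW].

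The K-energy is
$$
K(\varphi)=\operatorname{Ent}(\varphi)-s\mathcal B(\varphi,0)-\int\varphi\,\theta\wedge(2\omega+dd^c\varphi).\tag{7}
$$
Its derivative is $dK(\xi)=-(F+s\varphi+P,\xi)_\varphi$. Hence $\dot K=-(\dot\varphi,\dot\varphi)_\varphi$ along the flow. By (6), the Euler–Lagrange equation of the JKO-type scheme
$$
u_{k+1}=\operatorname*{argmin}_u\Big\{K(u)+\frac1\tau\mathcal B(u,u_k)\Big\}
$$
is (2); see also [Z, §4].

The following Gronwall argument also appears in [CT, §3].

**Lemma 4.** *There are $C_0,C$, depending only on $(X,\omega)$, such that $\mathcal L=K+C_0(1+\mathcal B(\cdot,0))$ satisfies*
$$
\operatorname{Ent}(\varphi(t))\le\mathcal L(\varphi(t))\le e^{Ct}\mathcal L(\varphi(0)).
$$

*Proof.* Write $\mathcal B=\mathcal B(\varphi,0)$. Since $\int\theta\wedge\omega=0$, the Poincaré inequality for $\omega$ and integration by parts bound the last term of (7) in absolute value by $C(1+\mathcal B)$. So $\mathcal L\ge\operatorname{Ent}+\mathcal B$ for large $C_0$. By (6),
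$$
\dot{\mathcal L}=-(\dot\varphi,\dot\varphi)_\varphi+C_0(\varphi,\dot\varphi)_\varphi\le\tfrac34C_0^2\,\mathcal B\le C\mathcal L .\qquad\blacksquare
$$

## 3. Entropy controls the volume form

For a fixed Kähler form $\beta$, write $\beta_\psi=\beta+dd^c\psi$. We use three classical facts.

- Every smooth positive volume form of mass $\int\beta^2$ equals $\beta_\psi^2$ for a smooth Kähler potential $\psi$ (Yau [Y]).
- If its density is bounded in $L^2(\omega^2)$, then $\operatorname{osc}\psi$ is bounded (Kołodziej [K]).
- There are $\alpha,C>0$ with $\int e^{-2\alpha\psi}\omega^2\le C$ for all $\beta$-psh $\psi$ with $\sup\psi=0$ (Tian [T]).

Comparison with auxiliary Monge–Ampère equations follows an idea of Chen–Cheng [CC].

**Lemma 5.** *Let $\psi$ be a smooth Kähler potential for $\beta$ with $\beta_\psi^2=f\omega^2$. Suppose that $f\le e^M$, where $M\ge1$, and that $\int f\log(e+f)\,\omega^2\le A'$. Then $\operatorname{osc}\psi\le C(\beta,\omega,A')M^{2/3}$.*

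*Proof.* Normalize all potentials in this proof to have supremum zero. Solve $\beta_\rho^2=c\,e^{-\alpha\psi}\omega^2$, where $c$ is the normalizing constant. The facts above give $C^{-1}\le c\le C$ and $\rho\ge-C$.

At a minimum point of $\psi-\rho$ we have $e^M\ge f\ge ce^{-\alpha\psi}$. Hence $\psi\ge-CM$ at that point, and therefore everywhere. This estimate used only $f\le e^M$.

Next solve $\beta_\xi^2=c'f\log(e+f)\,\omega^2$. Here $C^{-1}\le c'\le1$, and the estimate just proved gives $\xi\ge-CM$. Let $0<\varepsilon\le\frac12$. At a minimum point of $\psi-\varepsilon\xi-\frac12\rho$ we have $\beta_\psi\ge\varepsilon\beta_\xi+\frac12\beta_\rho$. At that point, therefore,
$$
1\ge c'\varepsilon^2\log(e+f),\qquad f\ge\tfrac c4e^{-\alpha\psi},
$$
and so $\psi\ge-C\varepsilon^{-2}$ there. It follows that $\psi\ge-C(\varepsilon^{-2}+\varepsilon M)$ everywhere. Take $\varepsilon=\frac12M^{-1/3}$. $\blacksquare$

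**Lemma 6.** *If $\operatorname{Ent}(\varphi)\le A$ and $M=1+\max F$, then $\|\varphi\|_\infty+\|P\|_\infty\le C(A)M^{2/3}$.*

*Proof.* Lemma 5 gives the bound on $\varphi$. Fix $a>0$ so small that the forms $\omega\pm a\theta$ are Kähler and their common volume $v=1+a^2\int\theta^2$ lies in $[\frac34,1]$.

Choose a smooth function $0\le\zeta\le1$ equal to $1$ on $\{P\le-1\}$ and to $0$ on $\{P\ge0\}$. The median normalization gives $\int\zeta\mu\le\frac12$. Hence $h=\zeta+v-\int\zeta\mu$ takes values in $[\frac14,2]$, has integral $v$, and exceeds $1$ on $\{P\le-1\}$.

Solve $(\omega+a\theta+dd^c\psi)^2=h\mu$. Lemma 5 gives $\operatorname{osc}\psi\le CM^{2/3}$. At a maximum point of $\psi-\varphi-aP$,
$$
\omega+a\theta+dd^c\psi\le\omega_\varphi+aH .
$$
The right side has $\omega_\varphi$-trace $2$. So $h\le1$ at this point, which forces $P>-1$ there. Consequently
$$
-aP\le a+\operatorname{osc}\psi+\operatorname{osc}\varphi\quad\text{on }X .
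$$
Replacing $(\theta,P)$ by $(-\theta,-P)$ gives the other bound. $\blacksquare$

We say that an estimate holds *after a delay* if it holds on $[t_1,T]$ for every $t_1>0$, with constants allowed to depend on $t_1$. After proving such an estimate we move the time origin to $t_1$. This happens only finitely many times in the proof of each bound.

**Proposition 7.** *Under the hypotheses of Theorem 2, after a delay,*
$$
|F|+|\varphi|+|P|+|\dot\varphi|\le C .\tag{8}
$$

*Proof.* Let $M(t)=1+\max F(t)$ and $y(t)=t^3M(t)$. By (4) and Lemma 6, $|\dot\varphi-F|\le CM^{2/3}$.

Fix $b\ge4$ with $\pm\operatorname{Ric}(\omega)\le(b-1)\omega$, and put $U=t^3F-bt^2\varphi$. Then $|bt^2\varphi|\le Cy^{2/3}$, so for every $t$
$$
y(t)-1-Cy(t)^{2/3}\le\max_{X\times[0,T]}U .\tag{9}
$$
By (5) and $t\le1$,
$$
\Box U\le(3-b)t^2F+CtM^{2/3}.
$$
If the maximum of $U$ is attained at a time $t_*>0$, then $t_*^3F\le Cy(t_*)^{2/3}$ at the maximum point. Thus $\max U\le Cy(t_*)^{2/3}$, and (9) at time $t_*$ gives $y(t_*)\le C$. Otherwise $\max U=0$.

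In both cases $\max U\le C$, and (9) gives $M(t)\le Ct^{-3}$. After a delay, therefore, $F\le C$ and $|\varphi|+|P|+|\dot\varphi-F|\le C$.

With the new time origin, (5) and $\sigma\ge2e^{-F/2}$ give
$$
\Box(tF+b\varphi)\ge(1+b)F+2e^{-F/2}-C .
$$
So $F\ge-C$ at any minimum point of $tF+b\varphi$ with $t>0$. It follows that $tF\ge-C$ everywhere. $\blacksquare$

## 4. Estimates for a single metric

In this section $\varphi$ is one Kähler potential with $|F|+|\varphi|+|P|\le C$. Constants depend on this bound and on $(X,\omega)$. We have
$$
w\ge C^{-1},\qquad C^{-1}w\le\sigma\le Cw,\qquad w^{-1}|\partial f|_\omega^2\le|\nabla f|^2\le Cw|\partial f|_\omega^2 .\tag{10}
$$
Put
$$
W=2+\max_Xw,\qquad Q(f)=\int\big(|\nabla f|^2+wf^2\big).
$$
If $\sum_a\zeta_a^2=1$, then
$$
\sum_aQ(\zeta_af)=Q(f)+\int f^2\sum_a|\nabla\zeta_a|^2 .\tag{11}
$$
For a fixed smooth partition, the right side is at most $CQ(f)$ by (10). This allows us to localize to fixed coordinate charts, where $\mu$ is comparable to Lebesgue measure. Balls $B_\delta$ refer to $\omega$ or to these charts.

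### 4.1 The harmonic form does not concentrate

**Lemma 8.** *For every smooth $\chi$ with $\omega_\chi\ge0$ and $\sup\chi=0$,*
$$
\int(-\chi)|H|^2\le C .
$$
*In particular, $\int_{B_\delta}|H|^2\le C/\log(1/\delta)$ for every ball of sufficiently small radius $\delta$.*

*Proof.* Let $\eta=\varphi-\chi$, so that $dd^c\eta=\omega_\varphi-\omega_\chi$. Expand (3) and integrate by parts:
$$
\int\eta|H|^2\mu=-\int\eta\,\theta^2-2\int P\,\theta\wedge(\omega_\varphi-\omega_\chi)+\int i\partial P\wedge\bar\partial P\wedge(\omega_\varphi-\omega_\chi).
$$
The first term is bounded because $\int|\chi|\,\omega^2\le C$. The second is bounded because $\pm P\theta\le C\omega$ and $\int\omega\wedge\omega_\varphi=\int\omega\wedge\omega_\chi=1$. The third is at most
$$
\int i\partial P\wedge\bar\partial P\wedge\omega_\varphi=-\int P\,dd^cP\wedge\omega_\varphi=\int P\,\theta\wedge\omega_\varphi\le C .
$$
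Since $\varphi$ and $\|H\|_2$ are bounded, the first claim follows.

For the second, take coordinates centered at the center of the ball and use $\chi=c\,\zeta(z)\log(|z|^2+\delta^2)$. Here $\zeta$ is a fixed cutoff, equal to $1$ near $0$ and supported in $\{|z|<\frac12\}$. The constant $c>0$ can be chosen independently of $\delta$ and of the center. $\blacksquare$

### 4.2 A Sobolev inequality with logarithmic loss

**Lemma 9.** *Let $f$ be Lipschitz, and suppose $\Lambda\le w\le e^L\Lambda$ on its support, where $L\ge1$. Then*
$$
\|f\|_4^2\le C\sqrt L\;Q(f).
$$

The slicing below is inspired by the proof of the volume–capacity inequality in [ACKPZ].

*Proof.* We may assume that $f\ge0$ is nonzero and compactly supported in a chart. In this proof we use Lebesgue measure $dA_1dA_2$ in the coordinates $(z_1,z_2)$. Put $D=\int|\nabla f|^2$. We first prove
$$
\|f\|_2^2\le C\sqrt L\;|\{f>0\}|^{1/2}D .\tag{12}
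$$

*Slicing.* By symmetry, assume that at least half of $\int f^2$ comes from the set $S=\{f>0,\ g_{1\bar1}\ge g_{2\bar2}\}$. On $S$ we have $g_{1\bar1}\ge\Lambda/C$. Define
$$
m(z_2)=\int f^2g_{1\bar1}\,dA_1,\qquad d(z_2)=\int\frac{|f_1|^2}{g_{1\bar1}}\,dA_1 .
$$
The vector field $Y=\partial_2-(g_{2\bar1}/g_{1\bar1})\partial_1$ is orthogonal to $\partial_1$, and
$$
|\nabla f|^2=\frac{|f_1|^2}{g_{1\bar1}}+\frac{g_{1\bar1}}{\det g}|Yf|^2 .
$$
In particular $\int d\,dA_2\le D$.

The Kähler identity $\partial_2g_{1\bar1}=\partial_1g_{2\bar1}$ and integration by parts in $z_1$ give
$$
\partial_2m=2\int f\,(Yf)\,g_{1\bar1}\,dA_1 .
$$
By Cauchy–Schwarz and $\det g\le C$,
$$
\int_{\{m>0\}}|\partial_2\sqrt m|^2\,dA_2\le CD .\tag{13}
$$
The planar inequality $\|u\|_{L^2}\le C\|du\|_{L^1}$, applied to $u=f^2$ on each slice, gives
$$
\int f^4\,dA_1\le C\Big(\int f|f_1|\,dA_1\Big)^2\le C\,m(z_2)\,d(z_2).\tag{14}
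$$

*Slices with large $m$.* Put $v=(\sqrt m-\sqrt D)_+$. By (13) and the planar Moser–Trudinger inequality [M], for a uniform $c>0$,
$$
\int_{\{v>0\}}e^{cv^2/D}\,dA_2\le C\,|\{v>0\}|\le\frac CD\int m\,dA_2 .
$$
Let $\kappa\ge4$. On $\{m>\kappa D\}$ we have $v^2\ge m/4$, and hence $m\le CDe^{-c\kappa/8}e^{cv^2/D}$. Since $\int m\,dA_2\le Ce^L\Lambda\|f\|_2^2$, we obtain
$$
\int_{S\cap\{m>\kappa D\}}f^2\le\frac C\Lambda\int_{\{m>\kappa D\}}m\,dA_2\le Ce^{L-c\kappa/8}\|f\|_2^2 .
$$
Choose $\kappa=C_1L$ with $C_1$ so large that the right side is at most $\frac14\|f\|_2^2$. Then Cauchy–Schwarz and (14) give
$$
\tfrac14\|f\|_2^2\le\int_{\{m\le\kappa D\}}f^2\le|\{f>0\}|^{1/2}(C\kappa D^2)^{1/2}.
$$
This proves (12).

*Truncation.* We conclude as in [BCLS]. For $k\in\mathbb Z$ let $f_k=\min\{(f-2^k)_+,2^k\}$ and $a_k=|\{f>2^k\}|$. Inequality (12) for $f_k$ gives
$$
4^ka_{k+1}\le C\sqrt L\,a_k^{1/2}\int|\nabla f_k|^2 .
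$$
Multiply by $4^k$ and sum over $k$. The finite sum $\Sigma=\sum_k16^ka_k$ then satisfies $\Sigma\le C\sqrt L\,\Sigma^{1/2}D$. Since $\Sigma$ is comparable to $\|f\|_4^4$, the lemma follows. $\blacksquare$

### 4.3 Two bounds for the potential $|H|$

**Proposition 10.** *For every $\varepsilon>0$ there is a uniform $N=N(\varepsilon)$ such that, for all smooth $f$,*
$$
\int|H|f^2\le\varepsilon\int|\nabla f|^2+W^N\int f^2 .
$$

*Proof.* Let $\delta=W^{-j}$ with $j$ large. Take a partition $\sum\zeta_a^2=1$ subordinate to $\delta$-balls $B_a$, with $\sum|\partial\zeta_a|^2_\omega\le C\delta^{-2}$. Lemma 9 applies on all of $X$ with $L\le C\log W$. By Lemmas 8 and 9, (10) and (11),
$$
\int|H|f^2\le\sum_a\|H\|_{L^2(B_a)}\|\zeta_af\|_4^2\le C\sqrt{\frac{\log W}{j\log W}}\int\big(|\nabla f|^2+W^{2j+1}f^2\big).
$$
Choose $j$ so that $Cj^{-1/2}\le\min(\varepsilon,1)$. $\blacksquare$

The second bound has no power of $W$, but it applies only to functions comparable to a power of $w$. We need a lemma first.

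**Lemma 11.** *Given $\varepsilon>0$ and $L\ge1$, there is a uniform $\Lambda_0$ with the following property. If $\Lambda\ge\Lambda_0$, and $f\ge0$ is Lipschitz with $\Lambda\le w\le e^L\Lambda$ on its support, then*
$$
\int|H|f^2\le\varepsilon\big(Q(f)+\|f\|_\infty\|f\|_2\big).
$$

*Proof.* We may assume that $f$ is nonzero and supported in a fixed compact subset of a chart. By (3), $|H|^2$ is smooth. Solve
$$
\omega_\psi^2=c_0(1+|H|^2)\mu,\qquad\sup\psi=0,
$$
and note that $c_0\ge C^{-1}$. Define
$$
\rho_1=e^\psi\operatorname{tr}_{\omega_\varphi}\omega_\psi,\qquad \rho_2=e^\psi\operatorname{tr}_\omega\omega_\psi .
$$

*A pointwise bound.* At a point choose coordinates in which $\omega$ is the identity and $\omega_\varphi=\operatorname{diag}(\lambda_1,\lambda_2)$, with $\lambda_1\ge w/2$. If $\omega_\psi=(p_{i\bar j})$, then $c_0|H|^2\le(p_{1\bar1}/\lambda_1)(p_{2\bar2}/\lambda_2)$. Hence
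$$
|H|\le Ce^{-\psi}w^{-1/2}(\rho_1\rho_2)^{1/2}.\tag{15}
$$

*A bound for $\rho_1$.* Multiply $\Delta e^\psi=\rho_1-e^\psi\sigma+e^\psi|\nabla\psi|^2$ by $f^2$ and integrate by parts. Cauchy–Schwarz and $e^\psi\le1$ give
$$
\int f^2\rho_1\le\int\big(|\nabla f|^2+\sigma f^2\big)\le CQ(f).\tag{16}
$$

*A bound for $\rho_2$.* We have $e^\psi\omega_\psi\le\omega+dd^ce^\psi$. In the chart, the right side is $dd^cu$ for a uniformly bounded psh function $u$. The spherical means of $u$ are convex in $\log r$, with slope a constant multiple of $r^{-2}\int_{B_r}\Delta_{\rm eucl}u$. Therefore, for small $\ell$,
$$
\int_{B_\ell}\rho_2\le\frac{C\ell^2}{\log(1/\ell)} .\tag{17}
$$

*Mollification.* Fix $0<\kappa<1$ and define $\ell>0$ by
$$
\ell^2=\frac{\kappa^2\|f\|_2^2}{\Lambda\,Q(f)} .
$$
Since $Q(f)\ge\Lambda\|f\|_2^2$, we have $\ell\le1/\Lambda$. Let $f_\ell$ be the average of $f$ over Euclidean balls of radius $\ell$. By (10),
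$$
\|f-f_\ell\|_2^2\le C\ell^2e^L\Lambda\,Q(f)=Ce^L\kappa^2\|f\|_2^2 .\tag{18}
$$
By Jensen's inequality, Fubini's theorem and (17),
$$
\int f_\ell^2\rho_2\le\frac{C\|f\|_2^2}{\ell^2\log(1/\ell)}\le\frac{C\Lambda\,Q(f)}{\kappa^2\log\Lambda}.\tag{19}
$$

*Conclusion.* Let $a>0$. Lemma 8 gives $\int_{\{\psi<-a\}}|H|^2\le C/a$, which controls the integral over $\{\psi<-a\}$.

On $\{\psi\ge-a\}$, write $f^2=f(f-f_\ell)+ff_\ell$. Estimate the first part by (3) and (18), and the second by (15), (16) and (19). Altogether,
$$
\int|H|f^2\le C\big(a^{-1/2}+\kappa e^{L/2}\big)\|f\|_\infty\|f\|_2+\frac{Ce^a}{\kappa\sqrt{\log\Lambda}}\,Q(f).
$$
Choose $a$ large and $\kappa$ small, and then $\Lambda_0$ large. $\blacksquare$

**Proposition 12.** *Let $p,b\ge1$ and $\varepsilon>0$. If $f>0$ is smooth and $b^{-1}w^p\le f^2\le bw^p$, then*
$$
\int|H|f^2\le\varepsilon Q(f)+C(p,b,\varepsilon).
$$

*Proof.* Choose $0\le\zeta\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\zeta(x-k)^2=1$, and put $f_k=f\,\zeta(\log f-k)$. Then $\sum f_k^2=f^2$, and $\sum Q(f_k)\le CQ(f)$ by (11).

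On the support of $f_k$ we have $\Lambda_k\le w\le e^L\Lambda_k$, where
$$
\Lambda_k=(b^{-1}e^{2k-2})^{1/p},\qquad L=4+2\log b .
$$
On that support, $f$ varies by a factor of at most $e^2$, and $f^2=\sum_{|j-k|\le1}f_j^2$. So Lemma 9 gives
$$
\|f_k\|_\infty\|f_k\|_2\le e^2\|f\|^2_{L^4(\operatorname{supp}f_k)}\le C\sqrt L\sum_{|j-k|\le1}Q(f_j).
$$
Apply Lemma 11 with a sufficiently small parameter. It yields $k_0=k_0(p,b,\varepsilon)$ such that
$$
\sum_{k>k_0}\int|H|f_k^2\le\varepsilon Q(f).
$$
The remaining terms sum to at most $e^{2k_0+2}\int|H|$, which is bounded by (3). $\blacksquare$

## 5. Proof of Theorem 2

By Proposition 7 we may assume (8). Then Section 4 applies at each time with uniform constants.

The standard Aubin–Yau inequality is
$$
\Delta\log w\ge-\frac{\operatorname{tr}_\omega\operatorname{Ric}(\omega_\varphi)}w-C\sigma .
$$
We have $\operatorname{Ric}(\omega_\varphi)=\operatorname{Ric}(\omega)-dd^cF$ and $\partial_t\omega_\varphi=-\operatorname{Ric}(\omega_\varphi)+s\omega_\varphi+H$. With (10), these give
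$$
\Delta\log w\ge\frac{\Delta_\omega F}w-Cw,\qquad \Box\log w\le|H|+Cw .\tag{20}
$$
By (5) and (8),
$$
|R|\le Cw,\qquad\Box\varphi\ge cw-C,\qquad\Box(F^2)\le Cw-2|\nabla F|^2 .\tag{21}
$$
Finally, $\dot\mu=(\Delta F+R)\mu$. So for any smooth $V=e^h$,
$$
\begin{aligned}
\frac d{dt}\int V&=\int V\big(\Box h+R-|\nabla h|^2-\langle\nabla h,\nabla F\rangle\big)\\
&\le\int V\big(\Box h-\tfrac12|\nabla h|^2+\tfrac12|\nabla F|^2+Cw\big).
\end{aligned}\tag{22}
$$

### Step 1. After a delay, $\|w\|_p\le C_p$ for every finite $p\ge1$

Take $h=p\log w-\lambda\varphi+F^2$ and $y=\int V$. By (20) and (21),
$$
\Box h\le p|H|+(Cp-c\lambda)w+C\lambda-2|\nabla F|^2 .
$$
Fix $\lambda=\lambda(p)$ large. Then (22) gives
$$
y'\le p\int|H|V-2Q(\sqrt V)+Cy .
$$
The function $V$ is uniformly comparable to $w^p$. Apply Proposition 12 with $f=\sqrt V$ and $\varepsilon=1/p$, followed by Hölder's inequality:
$$
y'\le-\int wV+Cy+C\le-c\,y^{1+1/p}+C .
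$$
Hence $y(t)\le C(1+t^{-p})$, independently of $y(0)$.

### Step 2. An interpolation estimate

Put $Z=1+|\nabla F|^2$. We claim that for every $\kappa>0$, at each time,
$$
W\le C_\kappa\|Z\|_4^{\kappa}.\tag{23}
$$
We use Moser iteration, in the spirit of Chen–He [CH]. Multiply the first inequality of (20) by $w^p\mu=w^pe^F\omega^2$, where $p\ge2$, and integrate by parts:
$$
p\int w^p|\nabla\log w|^2\le\int w^{p-1}\Big(|\partial F|_\omega^2+(p-1)\langle\partial\log w,\partial F\rangle_\omega\Big)+C\int w^{p+1}.
$$
By (10) and Young's inequality,
$$
\int w^p|\nabla\log w|^2\le C\int w^p(Z+w),
$$
with $C$ independent of $p$.

Apply the Sobolev inequality of the fixed metric $\omega$ to $f=w^{p/2}$, and use (10) again:
$$
\|f\|_4^2\le Cp^2W^2\int Zf^2\le Cp^2W^2\|Z\|_4\|f\|_{8/3}^2 .
$$
Equivalently,
$$
\|w\|_{2p}\le\big(Cp^2W^2\|Z\|_4\big)^{1/p}\|w\|_{4p/3}.
$$
Iterate with $p_j=(3/2)^jp_0$, so that $\sum_j1/p_j=3/p_0$. With Step 1 this gives
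$$
W\le C(p_0)\big(W^2\|Z\|_4\big)^{3/p_0}.
$$
For $p_0>6$ we obtain (23) with exponent $3/(p_0-6)$, which can be made arbitrarily small.

### Step 3. After a delay, $W\le C$

As in [CT], we estimate $\nabla F$ in a high $L^p$ norm. Proposition 10 replaces the smallness or continuity assumptions used there.

Let $G^2=|\nabla\nabla F|^2+|\nabla\bar\nabla F|^2$. In the Bochner formula, the Ricci term cancels against the one coming from the evolution of the metric. This leaves
$$
\Box Z\le-G^2+(|H|+|s|)Z+2\langle\nabla R,\nabla F\rangle .
$$
We also have $|\Delta F|\le\sqrt2\,G$ and $|\nabla\log Z|\le\sqrt2\,G/\sqrt Z$.

Fix $q\ge16(1+\sup F^2)$, and now take $h=q\log Z+F^2$. Since $q\nabla\log Z=\nabla h-2F\nabla F$,
$$
q|\nabla\log Z|^2\le\tfrac18|\nabla h|^2+\tfrac12|\nabla F|^2 .
$$
Using $\Box\log Z=Z^{-1}\Box Z+|\nabla\log Z|^2$ and (21), we get
$$
\Box h\le-q\frac{G^2}Z+q|H|+\frac{2q}Z\langle\nabla R,\nabla F\rangle+\tfrac18|\nabla h|^2-\tfrac32|\nabla F|^2+Cw .
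$$
Integrate the term containing $\nabla R$ by parts. Since $|R|\le Cw$ and $Z\ge1$,
$$
\begin{aligned}
2q\int\frac VZ\langle\nabla R,\nabla F\rangle
&=-2q\int\frac{VR}Z\big(\Delta F+\langle\nabla h-\nabla\log Z,\nabla F\rangle\big)\\
&\le C\int Vw\Big(\frac G{\sqrt Z}+|\nabla h|\Big)\\
&\le\int V\Big(q\frac{G^2}Z+\tfrac18|\nabla h|^2+Cw^2\Big).
\end{aligned}
$$
Insert these bounds into (22). For $y=\int V$ we obtain
$$
y'\le q\int|H|V-\int|\nabla\sqrt V|^2-\int ZV+CW^2y .
$$
The function $V$ is uniformly comparable to $Z^q$. Proposition 10 with $\varepsilon=1/q$ therefore gives, for a uniform $N\ge2$,
$$
y'\le-c\,y^{1+1/q}+CW^Ny .
$$

By (23) with $\kappa=1/(2N)$,
$$
W^N\le C\|Z\|_4^{1/2}\le Cy^{1/(2q)} .
$$
Hence $y'\le-\frac c2\,y^{1+1/q}+C$, and $y(t)\le C(1+t^{-q})$. Using (23) once more, we conclude that after a delay
$$
W+\|\nabla F\|_{2q}\le C .
$$

### Step 4. Higher regularity

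The metrics are now uniformly equivalent to $\omega$. Since $2q\ge32$, $F$ is bounded in $C^{1/2}$.

For the complex Monge–Ampère equation, bounds on $\|\varphi\|_\infty$, on $w$ and on a Hölder norm of $F$ imply a $C^{2,\alpha}$ bound on $\varphi$ for some $\alpha>0$ [W, TWWY].

Suppose that $\varphi$ is uniformly bounded in $C^{k+2,\alpha}$. Since $|\dot\varphi|\le C$, interpolation shows that the spatial derivatives of $\omega_\varphi$ of order at most $k$ are uniformly Hölder continuous in space and time. Interior Schauder estimates for $\Box F=R$ then bound $F$ in $C^{k+2,\alpha'}$ after a delay, for some $\alpha'>0$. Elliptic Schauder estimates for $\omega_\varphi^2=e^F\omega^2$ bound $\varphi$ in $C^{k+4,\alpha'}$. Induction on $k$ proves Theorem 2. $\blacksquare$

## 6. Proof of Theorem 1

**Long-time existence.** By [CZ] there is a unique smooth solution on a maximal interval $[0,T_*)$. Suppose $T_*<\infty$.

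Lemma 4 bounds the entropy on $[0,T_*)$. Apply Theorem 2 on intervals of a fixed length ending at times $t<T_*$. As $t\to T_*$, the metrics stay uniformly positive and $\varphi$ stays bounded in every $C^k$. By (4) and elliptic regularity for $P$, so does $\dot\varphi$.

Thus $\varphi(t)$ converges smoothly to a Kähler potential as $t\to T_*$. Restarting the flow from this potential contradicts maximality.

**Convergence.** Suppose the class contains a cscK metric, and take it as the reference metric $\omega$. We conclude as in the toric case [TZ], using two known results.

1. *Coercivity* [BDL]. The K-energy is invariant under $\operatorname{Aut}_0(X)$, and there are $c,C>0$ such that, for all metrics $\omega'$ in the class,
$$
K(\omega')\ge c\inf_{\gamma\in\operatorname{Aut}_0(X)}\mathcal B(\gamma^*\omega',\omega)-C .
$$
This is usually stated with Aubin's $J$, which is comparable to $\mathcal B=I-J$.

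2. *Local stability* [CZ, Theorem 1.3], [CT, Theorem 1.2]. A flow starting sufficiently close in $C^\infty$ to a cscK metric in its class converges to a cscK metric, exponentially in every $C^k$.

Since $K$ decreases along the flow, coercivity gives automorphisms $\gamma_k$, $k\in\mathbb N$, with $\mathcal L(\gamma_k^*\omega(k))\le C$. Each $t\mapsto\gamma_k^*\omega(k+t)$ solves (1). By Lemma 4 and Theorem 2, the metrics $\gamma_k^*\omega(t)$ with $t\in[k+1,k+2]$ are uniformly positive and bounded in $C^\infty$, independently of $k$.

As $K$ is bounded below, $\int_0^\infty(\dot\varphi,\dot\varphi)_\varphi\,dt<\infty$. Choose $t_k\in[k+1,k+2]$ along which the integrand tends to zero. The integrand is the squared norm of the gradient of $K$, so it is invariant under automorphisms. A subsequence of $\gamma_k^*\omega(t_k)$ therefore converges smoothly to a critical point of $K$, that is, to a cscK metric.

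Fix one large $k$ in this subsequence. By local stability and uniqueness, $\gamma_k^*\omega(t)$ converges exponentially to a cscK metric as $t\to\infty$. Hence so does $\omega(t)$.

Conversely, if the flow converges smoothly to a Kähler metric, then $K$ is bounded along it. The dissipation integral is then finite, so the limit is cscK. $\blacksquare$

## 7. Proof of Theorem 3

With Theorem 1 available, we can use Rothe's method. The argument below works in any dimension, on any compact time interval on which the flow is smooth.

Let $\mathcal X_m$ be the Sobolev space of order $m$ of functions with $\omega^2$-mean zero. In this section only, write
$$
\|e\|_m=\|(-\Delta_\omega)^{m/2}e\|_{L^2(\omega^2)} .
$$
Fix a large even $m$. Let $\Pi$ subtract the $\omega^2$-mean, and set $\mathcal F(u)=\Pi(F_u+su+P_u)$. The flow and the scheme become
$$
\dot v=\mathcal F(v),\qquad u_{k+1}-u_k=\tau\mathcal F(u_{k+1}),\qquad u_0=v(0).
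$$

**Linearization.** Apply the implicit function theorem to $(\theta+dd^cP)\wedge\omega_u=0$. It shows that $\mathcal F:\mathcal X_{m+1}\to\mathcal X_{m-1}$ is smooth near the compact curve $v([0,T])$. Its derivative at $v=v(t)$ is
$$
\mathcal Ae=\Pi(\Delta_ve+se+P'),\qquad\text{where}\quad dd^cP'\wedge\omega_v=-H_v\wedge dd^ce .
$$
The map $e\mapsto\Pi P'$ is bounded on $\mathcal X_m$. So Gårding's inequality gives, uniformly in $t\le T$,
$$
\langle\mathcal Ae,e\rangle_m\le-2c\|e\|_{m+1}^2+C\|e\|_m^2 .\tag{24}
$$
Choose $r>0$, independent of $t$, such that
$$
\mathcal N(e)=\mathcal F(v+e)-\mathcal F(v)-\mathcal Ae
$$
is $c$-Lipschitz from the closed $r$-ball of $\mathcal X_{m+1}$ to $\mathcal X_{m-1}$.

**One step.** Write $u_k=v(k\tau)+e_k$, and take $\mathcal A$ and $\mathcal N$ at time $(k+1)\tau$. The equation for $e=e_{k+1}$ is
$$
(1-\tau\mathcal A)e=a+\tau\mathcal N(e),\tag{25}
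$$
where
$$
a=e_k+v(k\tau)-v((k+1)\tau)+\tau\dot v((k+1)\tau).
$$
Thus $\|a\|_m\le\|e_k\|_m+C\tau^2$.

For small $\tau$, (24) and the Lax–Milgram theorem show that $(1-\tau\mathcal A)^{-1}$ exists. Its norm is at most $(2c\tau)^{-1}$ from $\mathcal X_{m-1}$ to $\mathcal X_{m+1}$, and at most $C\tau^{-1/2}$ from $\mathcal X_m$ to $\mathcal X_{m+1}$. The contraction principle therefore solves (25) in the $r$-ball, provided
$$
C\tau^{-1/2}\|a\|_m\le r/2 .\tag{26}
$$
Pairing (25) with $e$ and using (24) gives
$$
(1-C\tau)\|e_{k+1}\|_m\le\|e_k\|_m+C\tau^2 .
$$

**Induction.** Starting from $e_0=0$, this recursion gives $\|e_k\|_m\le C_T\tau$ for $k\tau\le T$. For small $\tau$, that bound also ensures (26) at every step.

Each $u_k$ constructed in this way is smooth, by elliptic bootstrapping in the equations for $F_{u_k}$ and $P_{u_k}$. By the uniqueness theorem in [Z], $\omega_{u_k}=\omega_k^\tau$. Since $m$ is arbitrary, Sobolev embedding completes the proof. $\blacksquare$
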